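# Uniqueness of imaginary geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $\chi>0$ and let $h$ be a whole-plane Gaussian free field. Suppose that a rule assigns to each point a curve from that point to infinity, and that these curves coalesce into a locally finite tree. Suppose also that the curves and their relative turning are locally determined by $h$ modulo $2\pi\chi$, and that the rule commutes with translations and dilations. We prove that the curves are the flow lines of $e^{i(kh/\chi+\theta)}$, in the sense of Miller and Sheffield, for a non-zero integer $k$ and a constant $\theta$. In particular they are forms of $\mathrm{SLE}_\kappa$ with $\kappa\in(0,4)$. We assume no conformal or rotational symmetry, no boundary values for the field along the curves, and no moment bounds. We do not even assume that the curves are non-crossing.

## 1 Introduction

### 1.1 Overview

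A smooth vector field has only one reasonable family of trajectories. When the vector field is not a function, one has to choose what a trajectory should mean, and different choices might lead to different curves. This paper shows that for the equation
$$\eta'(t)=e^{i(h(\eta(t))/\chi+\theta)},\tag{1.1}$$
with $h$ a Gaussian free field (GFF), there is no choice to make.

The accepted interpretation of (1.1) is *imaginary geometry*. It was developed by Miller and Sheffield [MS1, MS4], following Dubédat [Dub], Schramm and Sheffield [SS13] and Sheffield [She]. The construction is indirect. One samples an $\mathrm{SLE}_\kappa$ curve, and then a GFF in its complement whose boundary values are $\chi$ times the winding of the curve, plus a specific constant on each side. The result is a GFF in the whole domain, and the curve turns out to be a function of it. The uniqueness theorems of [Dub, MS1, MS4] say that there is only one curve *with these boundary values*. They leave open whether a different local procedure could extract a different geometry from the same field.

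We show that this is impossible. Every coalescing tree that can be read locally from the field, turning included, in a way that respects translations and dilations, is a tree of flow lines. Conformal covariance, the Loewner equation and the height gap all appear as conclusions. This gives a strong sense in which the answer of [MS1] to its opening question, whether (1.1) has a canonical solution, is the only possible one.

Earlier characterizations of SLE start from conformal invariance, as in Schramm's principle [Sch]. Earlier studies of its possible couplings with the GFF start from a Loewner evolution and a prescribed form of the conditional mean [Dub, IK, IKV]. The closest results in spirit are the axiomatic characterizations of Gaussian multiplicative chaos [Sha], of the Liouville quantum gravity metric [GM2], and of the conformally invariant metric on $\mathrm{CLE}_4$ [KKMT]. In [Sha] and [GM2], one axiom prescribes how the object changes when a function is added to $h$. We have no such axiom.

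### 1.2 Background and setting

We normalize the GFF as in [MS1], so that its covariance has singularity $-\log|z-w|$. Throughout, $h$ is a whole-plane GFF. Its average on the unit circle is independent of the field modulo constants, is integrable, has a positive density, and is uniform modulo $2\pi\chi$.

Let $G$ be the group of maps $z\mapsto az+b$ with $a>0$ and $b\in\mathbb C$. The law of $h$ modulo $2\pi\chi$ is invariant under $G$ and under adding constants. The null sets of $h$ are preserved by these operations and by adding a function in $C_c^\infty(\mathbb C)$.

For an integer $k\ne0$, define $\chi_0$ and $\kappa\in(0,4)$ by
$$\chi_0=\frac{\chi}{|k|}=\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2.\tag{1.2}$$
The **flow lines of $e^{i(kh/\chi+\theta)}$** are the flow lines of angle $\theta$ of the field $\operatorname{sgn}(k)h$ with parameter $\chi_0$, as constructed in [MS4].

A **ray** is a continuous curve $\eta:[0,\infty)\to\mathbb C$, taken modulo increasing reparameterization, which tends to infinity and is injective near each positive time. A **segment** is its restriction to a non-degenerate compact interval. We write $\eta^U$ for $\eta$ stopped on leaving an open set $U$.

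The pairs $0<s<t$ for which $\eta|_{[s,t]}$ is injective form a simply connected set. A **framing** of $\eta$ is a continuous branch $\vartheta(s,t)$ of $\arg(\eta(t)-\eta(s))$ on this set. It is unique up to a multiple of $2\pi$.

Suppose that a framed ray from $z$ first leaves $B=B(z,r)$ at time $t$. Let $\Theta(B)$ be the value of $\arg(\eta(t)-z)$ which is within $\pi/2$ of $\vartheta(s,t)$ for $s$ near $t$. If the rays from the centers of $B$ and $B'$ eventually coincide, frame them so that the framings agree on the common tail. Then $\Theta(B)-\Theta(B')$ depends only on the two rays. We call it their **relative turning**.

### 1.3 Main results

**Definition 1.1.** A **local tree** assigns to each $z\in\mathbb C$ a ray $\eta_z=\eta_z[h]$ from $z$, measurable in $h$, with the following properties. Each is required almost surely for each fixed choice of the points, sets and maps involved.

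1. *Covariance.* We have $\eta_z[h+2\pi\chi]=\eta_z[h]$, and $g(\eta_z[h\circ g])=\eta_{g(z)}[h]$ for $g\in G$.
2. *Coalescence.* Any two rays eventually coincide. If $\eta_z$ and $\eta_{z'}$ have a common segment (possibly with $z=z'$), they coincide from that segment on.
3. *Local finiteness.* Let $Z\subset\mathbb C$ be countable, $U$ bounded and open, and $\rho>0$. There is a random finite set $Q\subset U\cap\mathbb Q^2$ such that every segment of a ray $\eta_z$, $z\in Z$, which lies in $U$ and has diameter at least $\rho$ shares a segment with $\eta_q^U$ for some $q\in Q$.
4. *Locality.* For $U$ open and $z\in U$, the curve $\eta_z^U$ is determined by $h|_U$. If $U$ is connected and contains the closures of two discs $B,B'$, then $\Theta(B)-\Theta(B')$ is determined by $h|_U$.

Both parts of Axiom 4 hold for the trajectories of a smooth unit vector field $e^{if}$. The tangent of a trajectory has argument $f$, and the increments of $f$ can be computed along any path in $U$. The lattice counterpart is that differences of winding in a spanning tree are increments of a dimer height function [KPW, BLR].

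**Theorem 1.2.** *For every local tree there are a deterministic integer $k\neq0$ and a deterministic $\theta\in\mathbb R$ such that, for each $z$, almost surely $\eta_z$ is the flow line of $e^{i(kh/\chi+\theta)}$ from $z$. Conversely, these flow lines form a local tree for every $k\ne0$ and $\theta$.*

Thus each $\eta_z$ is a whole-plane $\mathrm{SLE}_\kappa(2-\kappa)$, with $\kappa$ given by (1.2), and the contour of the tree is a space-filling $\mathrm{SLE}_{16/\kappa}$.

**Corollary 1.3.**

(i) *Suppose that a local tree obeys the coordinate change rule $h\mapsto h\circ\psi-\chi\arg\psi'$ for rotations $\psi$. Then $k=1$, so it obeys this rule for all conformal maps.*

(ii) *No local tree is a function of the GFF modulo additive constants.*

The proof has three steps.

First, an algebraic argument shows that the rays have a framing which is a local function of the real-valued field. Adding $2\pi\chi$ to the field adds $2\pi k$ to this framing, and this defines $k$.

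Second, we condition on part of a ray and study the harmonic function
$$u=\frac k\chi\,(\text{conditional mean of }h)-(\text{harmonic extension of the winding}).$$
We prove that $u$ is bounded near the curve, and then that it is *exactly* constant along some segment. If it were not, local finiteness and scaling would force $u$ to oscillate by a definite amount at most scales around every boundary point. This would contradict the martingale convergence theorem. This step plays the role of the height gap lemma of [SS09], though the proof is different. It implies that some segment of the ray is a flow line.

Third, we show that the ray cannot leave this flow line. Points of departure are locally recognizable. If there were any, they would be dense along every flow line, including the segment just found.

We do not know whether the condition on turning in Axiom 4 can be dropped. We also do not prove that any approximation scheme for (1.1) converges. Theorem 1.2 identifies a limit once it is known to satisfy the axioms.

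### 1.4 Outline

Section 2 collects facts about the GFF and its flow lines. Section 3 constructs the framing. Section 4 finds a segment with an exact height gap. Section 5 identifies this segment and studies points of departure. Section 6 proves the main results.

## 2 The Gaussian free field

### 2.1 Basic properties

We use three standard consequences of the Markov property and the Cameron–Martin theorem; see [MS1, Section 3.1] and [SS13, Section 3].

**(G1)** Two GFFs with harmonic means have equivalent laws on any bounded open set whose closure lies in both domains. This extends up to a common boundary arc on which the means agree. The restrictions of a GFF to finitely many such sets with disjoint closures have joint law equivalent to the product of the marginals.

**(G2)** The germ $\sigma$-algebra of a GFF at a fixed interior or boundary point is trivial.

**(G3)** Let $F$ be a finite union of closed discs. If $X(h+f)=X(h)$ almost surely for each $f\in C_c^\infty(\mathbb C\setminus F)$, then $X$ is determined by the field in any neighborhood of $F$.

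For (G3), condition on the field on $F$. What remains is a Gaussian measure, which is ergodic under translation by a dense subspace of its Cameron–Martin space.

Let $h_r(y)$ be the average of $h$ against a fixed smooth radial probability density, scaled to have support in $B(y,r)$. Put
$$r_j=16^{-j},\qquad \mathcal G_n=r_{2n}\mathbb Z^2\cap B(0,2),$$
$$\mathbb A=\{1<|z|<8\},\qquad \mathbb A'=\{2<|z|<7\},\qquad \mathbb A''=\{4\le|z|\le6\}.$$
For a function $Y$ of the field, write $Y_{x,j}=Y(h(x+r_j\,\cdot))$. The use of near-independence across annuli in the next lemma follows [MQ, GM1, GM2].

**Lemma 2.1.** *Let $Y$ be almost surely finite, determined by $h|_{\mathbb A}$, and unchanged by adding $2\pi\chi$. There is a constant $L$ such that almost surely, for all large $n$ and all $x\in\mathcal G_n$, at most $n/10$ of the integers $j\in(n,2n]$ have $Y_{x,j}>L$.*

*Proof.* By stationarity and the Borel–Cantelli lemma, it suffices to bound the probability of failure at $x=0$ by $O(16^{-5n})$.

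We use [GM1, Lemma 3.1], which says the following. For $a>0$ and $b<1$ there is $p<1$ such that, if each event $E_j$ is determined by $h|_{r_j\mathbb A}$ modulo constants and has probability at least $p$, then fewer than $bm$ of $E_1,\dots,E_m$ occur with probability $O(e^{-am})$.

Choose $L$ with $\mathbf P[Y>L]\le\epsilon^2$. Let $E_j$ be the event that $Y(h(r_j\,\cdot)+c)>L$ for at most a fraction $\epsilon$ of the values $c\in[0,2\pi\chi]$. This event does not depend on the additive constant, and $\mathbf P[E_j]\ge1-\epsilon$. For small $\epsilon$, at most $n/20$ of the $E_j$ with $j\in(n,2n]$ fail, except with probability $O(16^{-5n})$.

Take a smooth $f$ supported in $\{3/4<|z|<12\}$ and equal to $1$ on $\mathbb A$. The functions $f(\cdot/r_j)$ have disjoint supports and equal Dirichlet norms. Hence
$$h=h^\perp+\sum_{n<j\le2n}\xi_jf(\cdot/r_j),$$
where the $\xi_j$ are i.i.d. Gaussians independent of $h^\perp$. The $E_j$ depend only on $h^\perp$. Given $h^\perp$, the events $\{Y_{0,j}>L\}$ are independent. On $E_j$ the $j$th of them has probability at most $C\epsilon$, because $\xi_j$ has a bounded density modulo $2\pi\chi$. So at least $n/20$ of these occur with probability at most $2^n(C\epsilon)^{n/20}$. Now take $\epsilon$ small. ∎

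### 2.2 Local sets

Let $D$ be the unit disc $\mathbb D$, for the field $h$, or the half-plane $\mathbb H$, for a GFF on $\mathbb H$. A random closed set $A\supset\mathbb C\setminus D$ is a **stopping set** if $\{A\subset U\}$ is determined by the field in $U$, for each open $U$.

Stopping sets are local sets [SS13], [MS1, Lemma 3.6]. That is, let $\mathcal F_A$ be generated by $A$ and the field in its infinitesimal neighborhood. Given $\mathcal F_A$, the field off $A$ is a harmonic function $\mathfrak h_A$ plus a zero-boundary GFF. We need the following facts.

**(L1)** The function $\mathfrak h_A$ is the limit of the harmonic extensions of the field from the dyadic approximations of $A$, by backward martingale convergence. So on a component $O$ of the complement of $A$ it is a fixed measurable function $\mathfrak h_O$ of $O$ and of the field near $\overline O$.

**(L2)** If $A\subset A'$ are connected stopping sets, then $\mathfrak h_{A'}-\mathfrak h_A$ tends to zero at the points of $A$ which have positive distance from $A'\setminus A$ [MS1, Proposition 3.8].

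**(L3)** Let $d(y)=\operatorname{dist}(y,A)$. For $h$, or for a GFF on $\mathbb H$ with bounded mean, almost surely $|\mathfrak h_A(y)|\le C\log(2/d(y))$ for bounded $y$ with $d(y)\le1$, where $C$ is random.

To see (L3), note that the supremum of $|h_r(y)|/\log(2/r)$ over bounded $y$ and $r\le1$ is integrable, and that $\mathfrak h_A(y)=\mathbf E[h_r(y)\mid\mathcal F_A]$ for $r<d(y)$.

Let $\varphi$ map $\mathbb H$ conformally onto a component of the complement of $A$. On bounded sets, Koebe's theorems give $d(\varphi(w))\ge c(\operatorname{Im}w)^2$ and a logarithmic bound on $\arg\varphi'$. Hence
$$|\mathfrak h_A(\varphi(w))|+|\arg\varphi'(w)|\le C\log(2/\operatorname{Im}w)\tag{2.1}$$
for bounded $w$ with $\operatorname{Im}w\le1$.

**Lemma 2.2.** *Let $v$ be harmonic in a half-disc centered at $0$, with $|v(w)|\le C\log(2/\operatorname{Im}w)$. If $v$ vanishes continuously on the diameter away from $0$, then it also does so at $0$.*

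*Proof.* The odd reflection of $v$ is harmonic in a punctured disc, so it has an expansion $\sum_{m\geq1}(a_mr^m+b_mr^{-m})\sin mt$. Since $\int|v(re^{it})|\,dt=O(\log(1/r))$, every $b_m$ is zero. ∎

### 2.3 Flow lines

Fix $\kappa$ and $\chi_0$ as in (1.2), and put $\lambda=\pi/\sqrt\kappa$. Let $\hat h$ be a GFF on $\mathbb H$ with boundary values $-\lambda$ on $\mathbb R_-$ and $\lambda$ on $\mathbb R_+$.

**(F1)** The flow line $\zeta$ of $\hat h$ from $0$ is an $\mathrm{SLE}_\kappa$. Let $f_t$ be its centered Loewner map. At each stopping time $t$, the set $\zeta([0,t])$ is local, with conditional mean
$$\lambda-\frac{2\lambda}\pi\arg f_t-\chi_0\arg f_t'.$$
Any $\mathrm{SLE}_\kappa$ coupled with $\hat h$ in this way is determined by $\hat h$ and equals $\zeta$ [MS1, Theorems 1.1 and 1.2].

**(F2)** Flow lines can be started at interior points. Until it leaves an open set, a flow line is determined by the field in that set. Flow lines obey the coordinate change rule $h\mapsto h\circ\psi-\chi_0\arg\psi'$. For the whole-plane GFF, they are whole-plane $\mathrm{SLE}_\kappa(2-\kappa)$ curves. These tend to infinity, do not return to their starting points, and can touch themselves only after winding around the starting point, so they are rays. Their multiple points are nowhere dense along the curve. See [MS4, Theorems 1.1 and 1.2, Sections 2 and 3].

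**(F3)** When two flow lines of the same angle meet, their height difference lies in $2\pi\chi_0\mathbb Z$. If it is zero, they merge. In the whole plane, any two flow lines of the same angle almost surely merge [MS4, Theorems 1.7 and 1.9].

**(F4)** Condition on a local set whose boundary includes one side of a simple flow line segment. Take a simple path from $0$ to that side which otherwise avoids the set. Suppose that a flow line following this path would arrive with height difference zero. Then with positive probability $\zeta$ stays near the path until it hits the segment with height difference zero [MS4, Lemma 3.9], [MW, Lemma 2.5]. By (G1), the boundary data away from the path play no role here.

**Lemma 2.3.** *Let $\zeta^i$ be the flow line of $\hat h$ from $i$. Let $A\subset\mathbb H$ consist of $\zeta^i$ up to a positive stopping time and, possibly, a deterministic closed Jordan domain $\overline U$. Suppose that $A$ is connected and that its outer boundary is not contained in $\overline U$. Then, given $\mathcal F_A$, with positive probability $\zeta$ merges into $\zeta^i$ at a point which $\zeta^i$ visits strictly before the stopping time.*

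*Proof.* Away from $i$ and $\overline U$, the set $A$ is locally a finite union of arcs, and its multiple points form a totally disconnected set. So its outer boundary includes one side of a simple segment of $\zeta^i$.

A simple path from $0$ to that side can first wind around $A$ any number of times, in either direction. Each turn changes the height difference by $2\pi\chi_0$, so some such path has height difference zero. Now apply (F4) and (F3). ∎

## 3 A local framing

Until Section 6 we fix a local tree. A framing of the tree is a measurable choice of framings of its rays which agree on common tails. We call it **local** if $\Theta(B)$ is determined by the field in any neighborhood of $\overline B$, for each disc $B$. In that case the framed curve $\eta_z^U$ is determined by $h|_U$.

**Proposition 3.1.** *The tree has a local framing. This framing is covariant under $G$, and there is a deterministic $k\in\mathbb Z$ such that adding $2\pi\chi$ to $h$ adds $2\pi k$ to it.*

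*Proof.* Write $X(B,B')$ for the relative turning. A function $f\in C_c^\infty$ supported off $\overline B\cup\overline{B'}$ is a finite sum of functions supported in small closed discs disjoint from $\overline B\cup\overline{B'}$. The complement of such a disc is connected. By Axiom 4, adding $f$ therefore does not change $X(B,B')$. By (G3), $X(B,B')$ is determined by the field near $\overline B\cup\overline{B'}$.

Take three discs $B_i$ with neighborhoods $U_i\supset\overline{B_i}$ which have disjoint closures. We have
$$X(B_1,B_2)=X(B_1,B_3)-X(B_2,B_3).$$
By (G1) and Fubini's theorem, we may freeze $h|_{U_3}$ at a typical value in this identity. Add to both terms on the right a value of the exit angle from $B_3$, which is now a constant. This gives
$$X(B_1,B_2)=F_1-F_2,$$
where $F_i$ is determined by $h|_{U_i}$ and equals the exit angle from $B_i$ modulo $2\pi$.

Choose the framing with $\Theta(B_1)=F_1$. Then $\Theta(B)=F_i+X(B,B_i)$ for $i=1,2$ and every disc $B$. A sufficiently small closed disc disjoint from $\overline B$ misses $\overline{U_1}$ or $\overline{U_2}$. So adding a function supported in it does not change $\Theta(B)$. By a partition of unity and (G3), the framing is local.

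Two local framings differ by $2\pi m$ for an integer $m$ which is determined by the germ of $h$ at $0$. By (G2), $m$ is deterministic. Applied to the framing computed from $h+2\pi\chi$, this gives $k$. Applied to the framing transported from $h\circ g$, it gives a homomorphism $m:G\to\mathbb Z$. Every element of $G$ has roots of all orders, so this homomorphism is zero. ∎

From now on all rays carry this framing, and we put $\alpha=k/\chi$.

We will often use the following consequence of Axioms 2 and 3. After an arbitrarily short initial piece is removed, any segment of a ray which lies in $U$ is a segment of $\eta_q^U$ for some rational $q\in U$.

**Lemma 3.2.** *There is a finite family $\Gamma$ of locally injective framed segments, determined by $h|_{\mathbb A}$, with the following property. For each $z\notin\mathbb A$, almost surely every excursion of $\eta_z$ into $\mathbb A$ which meets $\overline{\mathbb A'}$ is, from its first visit to $\overline{\mathbb A'}$ onward, a member of $\Gamma$. Adding $2\pi\chi$ to $h$ only adds $2\pi k$ to the framings in $\Gamma$.*

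*Proof.* Enumerate $\mathbb A\cap\mathbb Q^2$. Let $Q$ be the shortest initial list which satisfies Axiom 3, with $\rho=1/4$, for the segments of the curves $\eta_q^{\mathbb A}$, $q\in\mathbb A\cap\mathbb Q^2$. Then $Q$ is determined by $h|_{\mathbb A}$.

By the remark above, an excursion has joined one of the curves $\eta_q^{\mathbb A}$, $q\in Q$, by the time it first comes within distance $1/2$ of $\overline{\mathbb A'}$. By continuity, each of these curves has only finitely many times which are the first visit to $\overline{\mathbb A'}$ after a time at distance at least $1/2$ from it. Let $\Gamma$ consist of the parts of these curves after such times. ∎

## 4 The height gap

In this section we find a segment of a ray along which the field has flow line boundary values, up to two unknown constants.

By Axiom 1 we can choose $z_0\notin\overline{\mathbb D}$ so that $\eta=\eta_{z_0}$ hits $\frac12\overline{\mathbb D}$ with positive probability. Let $T$ be the hitting time, and put $A_t=(\mathbb C\setminus\mathbb D)\cup\eta([0,t])$. At stopping times of $\eta$, these are connected stopping sets.

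Say that $\eta$ **ends in a slit** at time $t$ if, for some $s<t$, it is injective on $[s,t]$ and $\eta((s,t])\cap A_s=\emptyset$. In that case let $\Omega_t$ be the component of $\mathbb C\setminus A_t$ adjacent to the slit. Let $\varphi_t:\mathbb H\to\Omega_t$ be a conformal map which sends $0$ to the tip and $\infty$ to a prime end off the slit. It extends continuously to the boundary, and it maps two intervals $I_-,I_+$ adjacent to $0$ homeomorphically onto the two sides of $\eta((s,t))$. Define
$$u_t=\alpha\,\mathfrak h_{A_t}\circ\varphi_t-\arg\varphi_t'.$$

On $\{T<\infty\}$ the point $\eta(T)$ has not been visited before. By local injectivity, $\eta$ ends in a slit $\eta((s_0,T])$ at time $T$. Call an open interval $J\subset(s_0,T)$ **flat** if $u_T$ extends continuously, with a constant value, to each of the two real intervals corresponding to $\eta(J)$.

**Proposition 4.1.** *Almost surely on $\{T<\infty\}$, there is a flat interval.*

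For the rest of this section we work on $\{T<\infty\}$ and drop the subscript $T$. Put
$$d(y)=\operatorname{dist}(y,A),\qquad \omega=\arg\varphi'\circ\varphi^{-1},\qquad v=u\circ\varphi^{-1}=\alpha\mathfrak h_A-\omega.$$
By the Koebe distortion estimate and (L3),
$$|\nabla\omega|\le4/d,\qquad|\nabla v|\le C/d^2.\tag{4.1}$$
Here and below, $C$ may depend on the field.

### 4.1 Winding and framing

**Lemma 4.2.** *There is $C<\infty$ with the following property. Let $y\in\Omega$, and let $x=\eta(s)$, with $s\in(s_0,T)$, be a point of $A$ nearest to $y$. If $t\in(s,T)$ and $\eta|_{[s,t]}$ is injective with diameter less than $d(y)$, then $|\omega(y)-\vartheta(s,t)|\le C$.*

*Proof.* Write $d=d(y)$ and $w=\varphi^{-1}(y)$. The preimage $\ell$ of the straight segment $[y,x)$ runs from $w$ to a point $a$ of $I$, where $I$ is $I_-$ or $I_+$. Let
$$\Psi(p,q)=\arg\frac{\varphi(p)-\varphi(q)}{p-q}$$
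be the continuous branch on $\mathbb H^2$ with $\Psi(p,p)=\arg\varphi'(p)$. It extends continuously to pairs of distinct points of $\mathbb H\cup I$. On pairs in $I$ it differs from $\vartheta$ by a constant.

First we move $q$ from $w$ to $a$ along $\ell$, keeping $p=w$. The argument of the numerator is constant. Put
$$M=\frac{\varphi^{-1}-w}{\varphi^{-1}-\bar w}.$$
Up to an error of $\pi$, the change in the argument of the denominator is the change of $\arg M$ along $(y,x)$. On the first half of this segment, that change is bounded by the distortion theorem in $B(y,d)$. At a point of the second half at distance $\rho$ from $x$, Beurling's estimate bounds the Green's function $-\log|M|$ by a constant times $\sqrt{\rho/d}$. This function is positive and harmonic in the disc of radius $\rho$ about that point. So $|\nabla\arg M|$ is at most a constant times $(\rho d)^{-1/2}$, which has bounded integral. Thus $\Psi(w,a)-\omega(y)$ is bounded.

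Next take $b\in I$ very close to $a$, with $\varphi(b)=\eta(t')$ and $s<t'<t$. Keeping $q=a$, move $p$ from $w$ along $\ell$, and then to $b$ along a circular arc centered at $a$ which does not meet $\ell$ again. The argument of $p-a$ changes by at most $\pi$. The argument of $\varphi(p)-x$ is constant on $\ell$. On the arc it changes by at most $2\pi$, because the image of the arc avoids the radius $[x,y]$ of $B(x,d)$ and stays in that disc.

This proves the bound with $t'$ in place of $t$. Finally $\eta((s,t])$ lies in the same slit disc, so $|\vartheta(s,t)-\vartheta(s,t')|\le2\pi$. ∎

### 4.2 Good annuli

A Brownian motion started within distance $\rho$ of an unbounded connected closed set hits that set before moving distance $2\rho$ with probability at least a universal $c_0>0$. Fix $\delta\in(0,1/10)$ so small that
$$(1-c_0)^{\lfloor1/(2\delta)\rfloor}\le16^{-48}.\tag{4.2}$$
We now define two random variables determined by $h|_{\mathbb A}$.

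The first controls the size of $v$. With $c=h_{1/2}(5)$, let
$$Y'=|\alpha|\sup_{y\in\mathbb A''}|h_{\delta/2}(y)-c|+\max_{\gamma\in\Gamma}\,\sup_s\,\inf_t\,|\vartheta_\gamma(s,t)-\alpha c|.$$
Here $s$ ranges over the times with $\gamma(s)\in\overline{\mathbb A'}$, and $t>s$ ranges over the times for which $\gamma|_{[s,t]}$ is injective with diameter less than $\delta$. By compactness one may take $t=s+\epsilon$ for a single $\epsilon>0$, so $Y'$ is finite. Since $2\pi\chi\alpha=2\pi k$, it is unchanged by adding $2\pi\chi$ to $h$.

The second controls the oscillation of $v$. Consider the simply connected components $O$ of the sets $\mathbb A'\setminus\bigcup_{\gamma\in\Gamma'}\gamma$, where $\Gamma'\subset\Gamma$. Let $O^*$ be the compact set of points of $O\cap\mathbb A''$ at distance at least $\delta$ from $\partial O$. Only finitely many $O$ have $O^*\ne\emptyset$. For each of them, choose a conformal map $\psi:\mathbb H\to O$ by a fixed measurable rule, and put
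$$u_O=\alpha\,\mathfrak h_O\circ\psi-\arg\psi',$$
with $\mathfrak h_O$ as in (L1).

Call an open interval $J\subset\mathbb R$ with rational endpoints *free* if $\psi$ extends continuously to $J$ with values in $\mathbb A'$, and $u_O$ has non-tangential limits $b_O$ almost everywhere on $J$. Writing $\mu_w$ for harmonic measure in $\mathbb H$ from $w$, set
$$m(O)=\sup_{J\text{ free}}\ \inf_{y\in O^*}\ \inf_{c\in\mathbb R}\ \int_J1\wedge(b_O-c)^2\,d\mu_{\psi^{-1}(y)}.$$
Put $m(O)=0$ if there is no free interval, or if the limit defining $\mathfrak h_O$ does not exist. Then $m(O)>0$ as soon as $b_O$ fails to be almost everywhere constant on some free interval.

Let $Y''$ be the maximum of $1/m(O)$ over those $O$ with $m(O)>0$, or $0$ if there are none. It is finite and unchanged by adding $2\pi\chi$ to $h$.

Apply Lemma 2.1 to $Y=Y'+Y''$ to obtain $L$. Let $h^*$ be obtained from $h$ by changing the sign of the zero-boundary GFF off $A$. Then $h$ and $h^*$ have the same conditional law given $\mathcal F_A$. In particular, they produce the same framed curve $\eta|_{[0,T]}$. Moreover
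$$\mathfrak h_A(y)=\tfrac12\big(h_r(y)+h_r^*(y)\big)\qquad\text{for }r<d(y).\tag{4.3}$$

Call $j$ **good** for $x$ if $Y_{x,j}\le L$ for both fields. For large $n$, each $x\in\mathcal G_n$ has at least $n/2$ good values $j\in(n,2n]$. Let $H_n$ be the union of the sets
$$\{y\in x+r_j\mathbb A'':d(y)\ge\delta r_j\}\tag{4.4}$$
over the $x\in\mathcal G_n$ with $d(x)\le2r_{2n}$ and the good $j\in(n,2n]$. Note that $d\le8r_{n+1}$ on $H_n$.

**Lemma 4.3.** *Fix the field and start a Brownian motion at a point of $\Omega$. The probability that it comes within distance $r_{2n}$ of $A$ before hitting $H_n$ is $O(16^{-20n})$.*

*Proof.* On this event, the Brownian motion comes within distance $r_{2n}$ of some $x\in\mathcal G_n$ with $d(x)\le2r_{2n}$. Fix such an $x$, and take $n$ large. For each good $j$, the path must hit $\partial B(x,5r_j)$ and then leave $x+r_j\mathbb A''$ without hitting $A$ or $H_n$. It must therefore travel distance $r_j$ while staying within distance $\delta r_j$ of $A$. By (4.2) and the strong Markov property, doing this at every good $j$ has probability at most $16^{-24n}$. There are $O(16^{4n})$ choices of $x$. ∎

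### 4.3 The gap is bounded

Let $N\subset\mathbb H$ be an open half-disc whose closed diameter lies in $I_-$ or $I_+$. Suppose that a set (4.4) meets $\varphi(N)$, and that $n$ is large. Then $B(x,8r_j)$ lies in a small neighborhood of a fixed compact subarc of $\eta((s_0,T))$. In particular it lies in $\mathbb D$ and avoids both endpoints of $\eta|_{[0,T]}$. So the rescaled Lemma 3.2 describes $A$ in $x+r_j\mathbb A'$.

**Lemma 4.4.** *The function $u$ is bounded near each point of $I_-\cup I_+$.*

*Proof.* We first show that there is $L'$ such that $|v|\le L'$ on $H_n\cap\varphi(N)$ for all large $n$.

Let $y\in\varphi(N)$ lie in the set (4.4), and write $r=r_j$. The circle through $y$ centered at $x$ meets $A$. Follow it from $y$ to the first point $y'$ with $d(y')=\delta r$. By (4.1), $|\omega(y)-\omega(y')|\le48\pi/\delta$. A point of $A$ nearest to $y'$ lies in $x+r\mathbb A'$, and hence on a member of the rescaled family $\Gamma$. Lemma 4.2 and the bound $Y'_{x,j}\le L$ now give
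$$|\alpha h_{\delta r/2}(y)-\omega(y)|\le L+C.$$
The same bound holds for $h^*$. The claim follows from (4.3).

Start a Brownian motion $B$ in $\varphi(N)$. Stop it at the first time $S$ at which it leaves $\varphi(N)$ or has $|v(B_S)|\le L'$. Let $d_*=\inf_{t<S}d(B_t)$. By Lemma 4.3, $\mathbf P[d_*<r_{2n}]=O(16^{-20n})$. So $\mathbf E[d_*^{-4}]<\infty$, and in particular $B_S\notin A$.

By (4.1), the square root of the quadratic variation of $v(B)$ up to time $S$ is at most $Cd_*^{-2}\sqrt S$, which is integrable. The stopped process is therefore a uniformly integrable martingale. It follows that
$$|u(w)|\le L'+\int_{\partial N\cap\mathbb H}|u|\,d\mu_w^N,$$
where $\mu_w^N$ is harmonic measure in $N$. By (2.1), the integral is bounded for $w$ in the concentric half-disc of half the radius. ∎

### 4.4 The gap is constant on a segment

*Proof of Proposition 4.1.* By Lemma 4.4 and Fatou's theorem, $u$ has non-tangential limits $b$ almost everywhere on $I_-\cup I_+$. If $b$ is almost everywhere constant on an interval, then $u$ extends continuously to that interval. So it suffices to show that every subinterval of $I_\pm$ contains an interval on which $b$ is almost everywhere constant. We can then apply this on one side of the slit, and again on the other side of the resulting arc.

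Suppose instead that $b$ is not almost everywhere constant on any subinterval of the diameter of a half-disc $N$ as above. The function $v$ is bounded in $\varphi(N)$. Let $B$ be a Brownian motion run until it leaves $\varphi(N)$, and let $V$ be the final value of the martingale $v(B)$. Let $e(y)$ be the variance of $V$ when $B$ starts from $y$. By martingale convergence,
$$e(B_t)=\mathbf E[V^2\mid B|_{[0,t]}]-\mathbf E[V\mid B|_{[0,t]}]^2\longrightarrow0\tag{4.5}$$
as $t$ increases to the exit time.

With positive probability, $\varphi^{-1}(B)$ exits through the open diameter of $N$. On this event, by Lemma 4.3 and the Borel–Cantelli lemma, $B$ visits a point $y_n\in H_n$ for every large $n$. The times of these visits tend to the exit time. We will show that $e(y_n)\ge1/L$ for large $n$, which contradicts (4.5).

Let $y=y_n$ lie in the set (4.4). Let $O$ be the component of $(x+r_j\mathbb A')\setminus A$ containing $y$. It is simply connected, because $A$ joins the two boundary circles. By Lemma 3.2, it is a rescaled copy of one of the domains in the definition of $Y''_{x,j}$, and $y\in O^*$. We use the notation $\psi,u_O,b_O,m(O)$ for this copy.

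The diameter of $O$ tends to zero, so by Beurling's estimate the same holds for $\varphi^{-1}(O)$. Thus $O\subset\varphi(N)$ for large $n$.

Put $F=\varphi^{-1}\circ\psi$. Let $J$ be an interval to which $\psi$ extends continuously with values in the open annulus $x+r_j\mathbb A'$. Then $\psi(J)\subset A$. By Schwarz reflection, $F$ maps $J$ analytically into the diameter of $N$, with $F'>0$ on $J$. Up to an additive constant,
$$u_O-u\circ F=\alpha(\mathfrak h_O-\mathfrak h_A)\circ\psi-\arg F'.$$
The first term tends to zero on $J$. This is (L2), applied to $A$ and the union of $A$ with the complement of the annulus. Hence $b_O$ exists and
$$b_O=b\circ F+\text{constant}\qquad\text{almost everywhere on }J.\tag{4.6}$$
When a Brownian motion from $y$ leaves $O$ through the prime end corresponding to $p\in J$, it also leaves $\varphi(N)$, and $V=b(F(p))$. Therefore $e(y)\ge m(O)$.

It remains to show that $m(O)>0$. Follow the circle through $y$ centered at $x$ until it hits $A$. This determines a point $a$ of the diameter of $N$. By continuity of $\varphi$, a small half-disc about $a$ lies in $\varphi^{-1}(O)$. Reflecting $F^{-1}$ across its diameter produces a free interval $J$. By (4.6) and our supposition, $b_O$ is not almost everywhere constant on $J$.

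So $m(O)>0$. Since $j$ is good for $x$, we get $m(O)\ge1/L$, as required. ∎

## 5 From one segment to the whole tree

### 5.1 Identification of a flat segment

Let $(s_1,s_2)$ be a flat interval. A point of $\eta((s_1,s_2))$ has positive distance from $A_{s_1}$, so some closed rational disc is first hit during $(s_1,s_2)$. We can therefore fix a disc such that, with $\sigma$ the minimum of $T$ and its hitting time, the event
$$E=\{\sigma\text{ lies in a flat interval}\}$$
has positive probability.

We condition on $\mathcal F_{A_\sigma}$ and fix a typical realization for which $E$ has positive conditional probability. By (G1), the conditional law of $h$ on relatively compact open subsets of $\Omega_\sigma$ is equivalent to its unconditioned law.

**Lemma 5.1.** *We have $k\ne0$.*

*Proof.* If $k=0$, then $\arg\varphi_T'$ has constant boundary values over a flat interval, so the ray is straight there. On $E$ it continues after time $\sigma$ in a direction which is known at time $\sigma$. By Axioms 2–4 and equivalence of laws, there is a deterministic straight segment $\ell$ which, with unconditioned probability $p>0$, is a segment of a ray from $\mathbb Q^2$.

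Take disjoint translates $\ell+z_n$ with $z_n\to0$. By Axiom 1, each is a segment of a ray from $\mathbb Q^2+z_n$ with probability $p$. So with probability at least $p$, infinitely many of them are. By Axioms 2 and 3, their second halves are segments of finitely many compact curves. This is impossible, since a compact curve cannot have infinitely many disjoint segments of a fixed positive diameter. ∎

Replacing the rule by $h\mapsto\eta_z[-h]$ if necessary, we assume from now on that $k>0$. Thus $\chi_0=1/\alpha$.

By locality and (G1), the curves $\eta_q^U$ are defined for any GFF whose domain contains $\overline U$. Let $\gamma$ be a locally injective curve in this domain. In the following definitions, $U$ is a rational disc and $q\in U$ is rational.

- The curve $\gamma$ is **carried by the tree** if, near each time, it agrees with a segment of some $\eta_q^U$.
- A time $t$ is a **defect** of $\gamma$ if, for every sufficiently small $U\ni\gamma(t)$, some $\eta_q^U$ runs along a segment of $\gamma$ ending at time $t$ and then fails to continue along $\gamma$.

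For the field $h$, Axioms 2 and 3 show that $t$ is a defect exactly when some ray from $\mathbb Q^2$ leaves $\gamma$ in this way. They also show that $\mathbb Q^2$ may be replaced here by $g(\mathbb Q^2)$, for any fixed $g\in G$. So defects are locally determined, covariant under $G$, and unaffected by adding $2\pi\chi$. At positive times, the rays themselves are carried by the tree and have no defects.

Let $\hat h$ and $\zeta$ be as in (F1). Given $\theta\in\mathbb R$, a univalent map $\varphi:\mathbb H\to\mathbb C$ and a branch of $\arg\varphi'$, put
$$h^\varphi=(\hat h+\chi_0\arg\varphi')\circ\varphi^{-1}-\theta\chi_0.$$
The map $\varphi$ takes the flow lines of $\hat h$ of angle zero to the flow lines of $h^\varphi$ of angle $\theta$.

**Proposition 5.2.** *There are $\theta$ and $\varphi$ for which, with positive probability, there is $\tau>0$ such that $\varphi\circ\zeta|_{(0,\tau)}$ is carried by the tree of $h^\varphi$ and has no defects.*

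*Proof.* Take $\varphi=\varphi_\sigma$ and $\tilde h=h\circ\varphi-\chi_0\arg\varphi'$. Under our conditioning, $\tilde h$ is a GFF on $\mathbb H$ with mean $\chi_0u_\sigma$.

*Step 1: the conditional mean.* Suppose that a stopping time $t$ falls in a flat interval $(s_1,s_2)$. Apply (L2) to $A_t\subset A_T$, and Schwarz reflection to $\varphi_t^{-1}\circ\varphi_T$. This shows that $u_t$ has constant boundary values on each side of $\eta((s_1,t))$.

Taking $t=\sigma$, and using (2.1) and Lemma 2.2 at the tip, we obtain constants $\beta,c$ such that
$$\chi_0u_\sigma(w)-\beta\arg w-c$$
vanishes on a real neighborhood of $0$. By (G1), on a small half-disc $N$ about $0$, the law of $\tilde h$ is equivalent to the law $\tilde{\mathbf P}$ of a GFF with mean $\beta\arg w+c$.

Let $\tilde\eta$ be the image under $\varphi^{-1}$ of $\eta$ after time $\sigma$. Stop it when it hits $\mathbb R$ or itself, or leaves $\frac12N$. Parameterize it by capacity, with driving function $W$ and centered Loewner maps $f_t$. It is determined by $\tilde h|_N$, and its initial segments are stopping sets. Let $M_t$ be the corresponding conditional mean of $\tilde h$.

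On $E$, for all sufficiently small rational $t>0$, the function
$$M_t-\big(\beta\arg f_t+c-\chi_0\arg f_t'\big)\tag{5.1}$$
tends to zero on both sides of $\tilde\eta((0,t))$. To see this, apply the first paragraph with the uniformizing map $\varphi\circ f_t^{-1}$. The two constants are the same as at time $\sigma$, because by (L2) they agree along $\eta((s_1,\sigma))$.

By (L1) and (L2), this boundary behavior is a property of $\tilde h|_N$. So it also holds with positive probability under $\tilde{\mathbf P}$, and we work under $\tilde{\mathbf P}$ from now on. There (5.1) also tends to zero on $\mathbb R\setminus\{0\}$ and at infinity, by (L2). After mapping by $f_t$, the bound (2.1) and Lemma 2.2 deal with the tip and the two sides of the base. So (5.1) vanishes identically whenever it has this boundary behavior.

Let $\tau$ be the supremum of the times, up to the lifetime of $\tilde\eta$, before which (5.1) vanishes at all rational times. This is a stopping time, and $\tilde{\mathbf P}[\tau>0]>0$.

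*Step 2: the driving function.* We follow the martingale argument of [Dub] and [MS1, Theorem 2.4]. For $z\notin\overline N$, the process $M_t(z)$ is a continuous martingale with
$$d\langle M(z)\rangle_t=4\big(\operatorname{Im}(1/f_t(z))\big)^2\,dt$$
by [MS1, Proposition 6.5]. Since $\arg f_t'(z)$ has finite variation, we must have $\beta\ne0$. The vanishing of (5.1) then shows that $\arg f_t(z)$, and hence $W$, is a semimartingale up to time $\tau$. Itô's formula gives
$$dM_t=\operatorname{Im}\frac1{f_t^2}\Big[(2\beta+2\chi_0)\,dt-\frac\beta2\,d\langle W\rangle_t\Big]-\beta\operatorname{Im}\frac1{f_t}\,dW_t.$$

Comparing quadratic variations yields $d\langle W\rangle_t=4\beta^{-2}\,dt$. The finite variation part must vanish for every $z$. Hence $W$ is a local martingale up to time $\tau$, and
$$\chi_0=1/\beta-\beta.$$
So $\tilde\eta|_{[0,\tau]}$ is a stopped $\mathrm{SLE}_{4/\beta^2}$. With positive probability it avoids $\mathbb R$ for a positive time, so $4/\beta^2\le4$. The only root of the last equation with $|\beta|\ge1$ is $\beta=-2/\sqrt\kappa=-2\lambda/\pi$.

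*Step 3: the flow line.* Choose $\theta$ so that $c+\theta\chi_0=\lambda$. Then $\hat h=\tilde h+\theta\chi_0$ has the law in (F1). Continue $\tilde\eta$ after time $\tau$ by the flow line of the conditional field. The resulting curve is an $\mathrm{SLE}_\kappa$ coupled with $\hat h$ as in (F1), so it equals $\zeta$.

Under the original conditional law, $\varphi\circ\tilde\eta$ is part of a ray. It is therefore carried by the tree and has no defects. These are properties of $\tilde h|_N$, so they also hold under $\tilde{\mathbf P}$. ∎

### 5.2 Defects are absent or everywhere

Fix $\theta$, and write $\zeta_z$ for the flow line of $h$ of angle $\theta$ from $z$. We do not yet know that defects are conformally covariant. The proof of the next proposition uses the compactness of univalent maps instead.

**Proposition 5.3.** *Suppose that $\zeta_0$ has a defect with positive probability. Then for every $\varphi$, the curve $\varphi\circ\zeta$ almost surely has defects for $h^\varphi$ at arbitrarily small times.*

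*Proof.* Put
$$\varphi_n(w)=\frac{\varphi(2^{-n}w)-\varphi(2^{-n}i)}{2^{-n}|\varphi'(2^{-n}i)|}.$$
Choose the branch of $\arg\varphi_n'(w)$ which differs from $\arg\varphi'(2^{-n}w)$ by a multiple of $2\pi k$ and lies in $[0,2\pi k)$ at $w=i$. This changes the corresponding field only by a multiple of $2\pi k\chi_0=2\pi\chi$. Along a subsequence, $\varphi_n$ converges locally uniformly to a univalent map $\varphi_\infty$, and the branches converge as well. We work along this subsequence.

It suffices to find $R,p>0$ such that, for large $n$,
$$\mathbf P\big[\varphi_n\circ\zeta\text{ has a defect for }h^{\varphi_n}\text{ before }\zeta\text{ leaves }B(0,R)\big]\ge p.\tag{5.2}$$
Indeed, $(\hat h,\zeta)$ is scale invariant and defects are covariant under $G$. So (5.2) says that, with probability at least $p$, the curve $\varphi\circ\zeta$ has a defect before $\zeta$ leaves $B(0,2^{-n}R)$. Defects then occur at arbitrarily small times with probability at least $p$, and by (G2) with probability one.

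Let $V$ be a disc centered at $0$ with $\overline V\subset\varphi_\infty(\mathbb H)$. By scale invariance, $\zeta_0$ has a defect before leaving $V$ with positive probability. Parameterize $\zeta_0$ by logarithmic capacity. By countability, there are numbers $a<b$ and a disc $U$ with $\overline U\subset V\setminus\{0\}$ such that the event
$$F=\{\zeta_0([0,a])\subset V,\ \ \zeta_0([a,b])\subset U,\ \ \zeta_0\text{ has a defect in }(a,b)\}$$
has positive probability. It is determined by the field in $V$. By (G1), it also has positive probability for $h^{\varphi_\infty}$.

For each $n\le\infty$, the flow line of $h^{\varphi_n}$ of angle $\theta$ from $0$ is $\varphi_n\circ\zeta^i$. For $n=\infty$, stop this flow line at time $a$ or on leaving $V$, and take its union with $\overline U$. The event $F$ is determined by this set and the field near it. On $F$ the set is connected. Its outer boundary is not contained in $\overline U$, since $0\notin\overline U$.

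Apply Lemma 2.3 to the preimage of this set. With positive probability, $F$ holds for $h^{\varphi_\infty}$ and $\zeta$ merges into $\zeta^i$ at a point which $\varphi_\infty\circ\zeta^i$ reaches strictly before capacity time $a$. Choose $R$ so that, with positive probability, this happens before $\zeta$ leaves $B(0,R)$. Enlarge $R$ so that $\varphi_n^{-1}(V)\subset B(0,R)$ for large $n$.

The capacity of the image under $\varphi_n$ of the part of $\zeta^i$ before the merging point converges as $n\to\infty$. So (5.2) follows once we know that
$$\mathbf 1_F(h^{\varphi_n})\to\mathbf 1_F(h^{\varphi_\infty})\qquad\text{in probability.}\tag{5.3}$$

The fields $h^{\varphi_n}$ converge almost surely as distributions near $\overline V$. On a slightly larger disc, each is a zero-boundary GFF plus an independent harmonic function, and these harmonic functions are tight. By the Cameron–Martin theorem, the laws of the $h^{\varphi_n}|_V$ are uniformly absolutely continuous with respect to a single law. Approximate $\mathbf 1_F$, in $L^1$ of that law, by $[0,1]$-valued continuous functions of finitely many averages of the field. This gives (5.3). ∎

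## 6 Proofs of main theorems

*Proof of Theorem 1.2, uniqueness.* Take $\theta$ and $\varphi$ from Proposition 5.2. By Proposition 5.3, the flow line $\zeta_0$ almost surely has no defects. By covariance, the same holds for each $\zeta_z$.

By Lemma 2.3, there is $R$ such that, with positive probability, $\zeta$ merges into $\zeta^i$ before $\zeta$ leaves $B(0,R)$ and before $\zeta^i$ leaves $B(i,1/2)$. By scaling and (G2), the corresponding event at scale $2^{-n}$ almost surely occurs for infinitely many $n$.

Combine this with Proposition 5.2. There are a point $z=\varphi(2^{-n}i)$ and a rational $q$ such that, for the field $h^\varphi$, the curves $\zeta_z$ and $\eta_q$ share a segment with positive probability, before either leaves some fixed compact subset of $\varphi(\mathbb H)$. By (G1), the same holds for $h$.

Since $\zeta_z$ has no defects, $\eta_q$ follows it forever once they share a segment. By Axiom 2 and (F3), the event $E_0$ that $\eta_0$ and $\zeta_0$ eventually coincide therefore has positive probability.

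We finish with a scaling argument of the kind used in [MS4, Section 3.4]. Let $R_0$ be the infimum of the radii $r$ such that $\eta_0$ and $\zeta_0$ have a common tail and both stay in $B(0,r)$ before it. The law of $R_0$ is scale invariant, so $R_0\in\{0,\infty\}$ almost surely. Thus $\eta_0=\zeta_0$ on $E_0$.

Conversely, if the two curves have a common initial segment, then $E_0$ holds, because there are no defects. So $E_0$ is determined by the germ of $h$ at $0$. By (G2) it has probability one. By translation, $\eta_z=\zeta_z$ almost surely for every $z$. ∎

*Proof of Theorem 1.2, converse.* Axiom 1 and the first part of Axiom 4 follow from (F2).

Two flow lines of the same angle which share a segment impose the same boundary values along it, by the argument of [MS1, Lemma 6.13]. So their height difference is zero, and (F3) gives Axiom 2.

The boundary values along a flow line are $\chi_0$ times its winding, plus fixed constants, for exactly one choice of framing. This choice is determined by the field near the starting point; see the discussion after [MS4, Theorem 1.1]. Flow lines merge with height difference zero, so these framings agree on common tails. This proves the second part of Axiom 4.

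For Axiom 3 we use the description of the flow line tree in [MS4] and [DMS, Section 1.4]. There are a real tree $\mathbb T$, coded by a two-sided Brownian motion, and a continuous proper map $\pi:\mathbb T\to\mathbb C$ induced by space-filling SLE. Closed balls of $\mathbb T$ are compact, and $\pi^{-1}(\mathbb Q^2)$ is dense. For each fixed $z$, the flow line from $z$ is almost surely the image of the path from $\pi^{-1}(z)$ to the unique end of $\mathbb T$.

Fix $U$ and $\rho$. By uniform continuity, there is $\epsilon>0$ such that every segment in $U$ of diameter at least $\rho$ has length at least $3\epsilon$ in $\mathbb T$. Such a segment has in its interior a point of $\pi^{-1}(U)$ whose height lies in $\epsilon\mathbb Z$ and which has a descendant at distance $\epsilon$. By compactness there are finitely many such points. For each of them choose a strict descendant in $\pi^{-1}(\mathbb Q^2)$, so close that the path between them lies in $\pi^{-1}(U)$. The images of these descendants form the required set $Q$. ∎

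*Proof of Corollary 1.3.* Flow lines whose angles differ modulo $2\pi$ are distinct.

For (i), let $\psi(z)=e^{i\beta}z$. The preimages under $\psi$ of the rays of $h$ are the flow lines of $e^{i(kh\circ\psi/\chi+\theta-\beta)}$. The rays of $h\circ\psi-\chi\beta$ are the flow lines of $e^{i(kh\circ\psi/\chi+\theta-k\beta)}$. These agree for every $\beta$ only if $k=1$. Conformal covariance then follows from (F2).

For (ii), adding a constant $c$ to $h$ changes the angle by $kc/\chi$. Since $k\ne0$, this changes the tree for small $c\neq0$. ∎
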